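# Scattering poles of manifolds with cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the scattering determinant of every manifold with hyperbolic cusps has infinitely many poles, whatever the metric on the compact part. More precisely, if there are $\kappa$ cusps, a disc of radius $T$ contains at least $(2\kappa/\pi+o(1))\,T\log T$ poles, unless the manifold belongs to an explicit exceptional class, on which the count is asymptotically linear. In dimension two the exceptions are the surfaces of revolution. The constant $2\kappa/\pi$ is attained by congruence surfaces.

## 1. Introduction

The Laplacian of a manifold with hyperbolic cusps has two kinds of discrete spectral data: its eigenvalues, and the poles of the scattering determinant $\varphi(s)$. Weyl's law counts the two together ([Mü2], [Pa], [Bo2]), but does not say how the total is divided. On congruence surfaces the eigenvalues dominate, whereas a surface with a generic metric has only finitely many eigenvalues ([CdV]).

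In this paper we determine how few the poles can be. For an arbitrary metric on the compact part it has, to our knowledge, not been known even that they are infinite in number. Let $N(T)$ be the number of poles in a disc of radius $T$, let $d+1$ be the dimension, and let $\kappa$ be the number of cusps.

We first describe the mechanism for the modular surface. With $\Lambda(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$, the Eisenstein series is
$$
y^s+\frac{\Lambda(2s-1)}{\Lambda(2s)}\,y^{1-s}+\frac{4\sqrt y\,K_{s-1/2}(2\pi y)}{\Lambda(2s)}\cos 2\pi x+\cdots .
$$
The poles come from the zeros of $\Lambda(2s)$, so $N(T)\sim(2/\pi)T\log T$. As a function of $s$, the Bessel function in the third term also has about $(2/\pi)T\log T$ zeros. This agreement has a reason. The Fourier coefficient is a function of bounded type in $\Re s>1/2$, so its zeros on the critical line have to be compensated by poles. The Bessel function depends only on the cusp, and is therefore present for every metric.

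The earlier lower bounds for $N(T)$ use the constant term instead, and depend on the curvature.

- For hyperbolic surfaces, Selberg [Se] studied $\varphi$ as a Dirichlet series. His estimates imply $N(T)\ge(2\kappa/\pi+o(1))T\log T$.
- Kelmer [Ke, Theorem 3] extended those estimates to hyperbolic manifolds. They imply the same bound multiplied by $d/(2d-1)$.
- Bonthonneau ([Bo1], [Bo2, Theorem 3]) treated an open dense set of negatively curved metrics, which includes all of them if $\kappa=1$. His formula gives $N(T)\ge c\,T\log T$ with $c>0$ depending on the metric.

These arguments start from an expansion of $\varphi$ over scattered geodesics, which is not available for a general metric. We replace it by three steps:

- **(1-1)** Form a $\kappa\times\kappa$ determinant of nonconstant Fourier coefficients of Eisenstein functions, and compare its real zeros with the poles of $\varphi$.
- **(1-2)** Classify the manifolds on which all these determinants vanish identically.
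- **(1-3)** Count the poles of those manifolds directly.

For (1-1) we write the argument of a function of bounded type as an increasing function plus a conjugate function. This is familiar from Levinson's theorem and from the theory of Toeplitz kernels ([Ko], [MP]). A related comparison, of $T\log T$ forced zeros with the $O(T)$ zeros allowed by exponential type, is used for quotients of $L$-functions in [Su, Section 5].

Step (1-2) is the main difficulty. It leads to an overdetermined problem close to the constant flow property, which Savo [Sa] characterized for analytic metrics. In our problem the boundary constants depend on the cusp and on $s$ in an unknown way. We combine the maximum principle with Belishev's boundary control method [Be].

Section 2 states the results, and Section 3 collects what we need on functions of bounded type. Steps (1-1), (1-2) and (1-3) are carried out in Sections 4, 5 and 6. Section 7 contains some remarks.

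## 2. Main Results

### 2.1. The scattering determinant

A *manifold with cusps* is a connected complete smooth Riemannian manifold $M$ of dimension $d+1\ge2$ that is the union of a compact manifold with boundary $M_0$ and $\kappa\ge1$ disjoint cusps
$$
Z_j=[a_j,\infty)_y\times\mathbb T_j,\qquad ds^2=y^{-2}(dy^2+dx^2),
$$
attached along $\partial M_0$. Here $\mathbb T_j=\mathbb R^d/\Lambda_j$ is a flat torus of volume one. Let $\Delta=\operatorname{div}\operatorname{grad}$. We use the following standard facts ([Mü1]; see also [CdV] and [Bo2, Section 1.1]).

- **(E1)** The spectrum of $-\Delta$ below $d^2/4$ consists of finitely many eigenvalues.
- **(E2)** For $\Re s>d/2$, $s\notin(d/2,d]$, there is a unique solution $E_j(s)$ of $(\Delta+s(d-s))E_j=0$ with $E_j-\mathbf 1_{Z_j}y^s\in L^2(M)$. It extends to a meromorphic function of $s\in\mathbb C$ with values in $C^\infty(M)$. In $\Re s\ge d/2$ it has finitely many poles, all in $(d/2,d]$.
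- **(E3)** The constant term of $E_j$ in $Z_k$ is $\delta_{jk}y^s+\phi_{jk}(s)y^{d-s}$, and $E_j(s)=\sum_k\phi_{jk}(s)E_k(d-s)$. The *scattering determinant* $\varphi=\det(\phi_{jk})$ satisfies $\varphi(s)\varphi(d-s)=1$.

Uniqueness gives $\overline{E_j(\bar s)}=E_j(s)$. We put
$$
s=\frac d2-iz,\qquad \Theta(z)=\varphi\Bigl(\frac d2-iz\Bigr),
$$
so that $\Re s>d/2$ corresponds to the upper half-plane $\mathbb C_+$, and $|\Theta|=1$ on $\mathbb R$. The *scattering phase* is the continuous odd function $\theta$ with $\Theta(t)=\Theta(0)e^{2\pi i\theta(t)}$. We denote by $N(T)$ the number of poles of $\varphi$ in $|s-d/2|\le T$, counted with multiplicity. Constants $C$ and implied constants may depend on $M$.

### 2.2. Collars and radial manifolds

Let $r_j=-\log a_j$. For $x\in\mathbb T_j$, let $r\mapsto\Psi_j(r,x)$ be the complete unit speed geodesic that equals $(e^{-r},x)\in Z_j$ for $r\le r_j$. Let $J_j(r,x)\ge0$ be the Jacobian of $\Psi_j:\mathbb R\times\mathbb T_j\to M$. It equals $e^{dr}$ for $r\le r_j$.

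For $L\ge r_j$, we call the open set
$$
C_j(L)=\Psi_j\bigl((-\infty,L)\times\mathbb T_j\bigr)
$$
a *collar* if, on $(-\infty,L)\times\mathbb T_j$, the map $\Psi_j$ is injective and $J_j$ is positive and independent of $x$. Its *front* is $\Psi_j(\{L\}\times\mathbb T_j)$, which is its topological boundary.

By the Gauss lemma, the metric on a collar is $dr^2$ plus an $r$-dependent metric on $\mathbb T_j$. Hence
$$
\Delta f(r)=J_j^{-1}(J_jf')' .\tag{2.1}
$$
Moreover, $r-r_j$ is the distance from $Z_j$ at the points of the collar outside $Z_j$, because a path can leave the collar only through its front.

We call $M$ *radial* if one of the following holds for some numbering of the cusps.

- **(R1)** $\kappa=1$, and some collar is dense in $M$.
- **(R2)** $\kappa=2$, the map $\Psi_1$ is a diffeomorphism onto $M$, $J_1$ is independent of $x$, and $r-\log y$ is constant on $Z_2$.

The radial surfaces are the planes, Möbius bands and cylinders of revolution (Section 7). Thus $M$ is not radial, for any metric, if $\kappa\ge3$ or if $M$ is a surface of negative Euler characteristic.

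### 2.3. Results on scattering poles

**Theorem 2.1.** *Let $M$ be a manifold with $\kappa$ cusps which is not radial. Then, for large $T$,*
$$
\theta(T)\ge\frac\kappa\pi T\log T-CT\sqrt{\log T},\qquad
N(T)\ge\frac{2\kappa}\pi T\log T-CT\sqrt{\log T}.\tag{2.2}
$$

**Theorem 2.2.** *If $M$ is radial, then $N(T)/T$ tends to a finite positive limit. Consequently, the scattering determinant of every manifold with cusps has infinitely many poles, and $M$ is radial if and only if*
$$
\liminf_{T\to\infty}\frac{N(T)}{T\log T}<\frac{2\kappa}\pi .
$$

The constant in Theorem 2.1 cannot be improved. For a principal congruence surface, $\varphi$ is a product of gamma factors, an exponential, and $\kappa$ quotients $L(2-2s,\bar\chi)/L(2s,\chi)$ of Dirichlet $L$-functions ([Hu]). Therefore $N(T)=(2\kappa/\pi)T\log T+O(T)$ in that case.

### 2.4. Results on eigenvalues

For a surface, let $N_{\rm pp}(T)$ be the number of eigenvalues of $-\Delta$ not exceeding $1/4+T^2$.

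**Theorem 2.3.** *Let $M$ be a surface with $\kappa$ cusps. If $M$ is not radial, then*
$$
N_{\rm pp}(T)\le\frac{\operatorname{vol}M}{4\pi}T^2-\frac{2\kappa}\pi T\log T+CT\sqrt{\log T}
$$
*for large $T$. If $M$ is radial, then*
$$
N_{\rm pp}(T)=\frac{\operatorname{vol}M}{4\pi}T^2-\frac{\kappa}\pi T\log T+O(T).
$$

The first two terms of the upper bound are those of the eigenvalue count of a congruence surface. So, to second order, no metric on a surface of negative Euler characteristic does better than the congruence law.

## 3. Functions of bounded type

### 3.1. Review of classical results

A meromorphic function on a half-plane is of *bounded type* if it is a quotient of two bounded holomorphic functions. Such functions form a field. On $\mathbb C_+$, this field contains the rational functions, the functions $e^{iaz}$ with $a\in\mathbb R$, the Fourier transforms of compactly supported integrable functions, and the Cauchy transforms of finite measures on $\mathbb R$. For the following facts see [dB, Chapter 1], [Ko, Chapter III] and [Le, Lectures 14–17].

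**(B1)** Let $F\not\equiv0$ be meromorphic in $\mathbb C$, holomorphic on $\mathbb R$, and of bounded type with finitely many poles in $\mathbb C_+$. Then $\log|F|\in L^1(dt/(1+t^2))$ and
$$
F(z)=\epsilon\,e^{iaz}\frac{B(z)}{B_0(z)}\,e^{H(z)},\qquad
H(z)=\frac1{\pi i}\int\Bigl(\frac1{t-z}-\frac t{1+t^2}\Bigr)\log|F(t)|\,dt .
$$
Here $|\epsilon|=1$, $a\in\mathbb R$, and $B$, $B_0$ are the Blaschke products formed with the zeros and the poles in $\mathbb C_+$. The zeros $w\in\mathbb C_+$ satisfy $\sum\Im w/|w|^2<\infty$.

**(B2)** (Kolmogorov.) In (B1), for every $X>0$ the set $\{t:|\Im H(t)|>X\}$ has measure $O(1/X)$ with respect to $dt/(1+t^2)$.

**(B3)** For $F$ holomorphic and of bounded type in $\Im z>d$, the *mean type* is
$$
\operatorname{mt}F=\limsup_{v\to+\infty}v^{-1}\log|F(iv)|.
$$
It is finite unless $F\equiv0$, and $\operatorname{mt}(F_1F_2)=\operatorname{mt}F_1+\operatorname{mt}F_2$. If $e^{-dt}p(t)\in L^2(0,\infty)$, then $\hat p(z)=\int_0^\infty p(t)e^{izt}dt$ is of bounded type there, and $\operatorname{mt}\hat p=-\inf\operatorname{supp}p$.

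**(B4)** (Krein, Cartwright, Levinson.) Let $D\not\equiv0$ be entire, and suppose that $D(z)$ and $D(-z)$ are of bounded type in $\mathbb C_+$, with mean types $h_+$ and $h_-$. Then $D$ has $(h_++h_-)T/\pi+o(T)$ zeros in $|z|\le T$.

### 3.2. Analytic properties of $E_j$ and $\Theta$

**Lemma 3.1.** *For every compactly supported distribution $\ell$ on $M$, the function $z\mapsto\ell(E_j(d/2-iz))$ is of bounded type in $\mathbb C_+$. So is $\Theta$.*

*Proof.* Take a nonzero function $\eta=\eta(y)\in C_c^\infty(M)$ supported in $Z_j$, higher in the cusp than the support of $\ell$. Let $h(y)$ solve the ordinary differential equation $(-\Delta-s(d-s))h=\eta$ and vanish below the support of $\eta$. Extend $h$ by zero to $M$. By variation of constants, $h$ is a combination of $y^s$ and $y^{d-s}$ for large $y$, and the coefficient of $y^s$ is $-k(s)$, where
$$
k(s)=\frac1{2s-d}\int\eta(y)\,y^{-s}\frac{dy}y .
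$$
Thus $h+kE_j\in L^2(M)$ for $s$ as in (E2), and this function equals $R\eta$ with $R=(-\Delta-d^2/4-z^2)^{-1}$. It follows that $\ell(E_j)=\ell(R\eta)/k$. The denominator is of bounded type.

By elliptic regularity, $u\mapsto\ell((1-\Delta)^{-n}u)$ is bounded on $L^2(M)$ for large $n$. Apply it to $R(1-\Delta)^n\eta$. The spectral theorem gives
$$
\ell(R\eta)=\int\frac{d\mu(\lambda)}{\lambda-z^2}
$$
with a finite complex measure $\mu$. By (E1), the part $\lambda<0$ is a rational function. For $\lambda\ge0$ we have
$$
\frac{2z}{\lambda-z^2}=\frac1{\sqrt\lambda-z}+\frac1{-\sqrt\lambda-z},
$$
so the remaining part is a Cauchy transform divided by $z$. This proves the first assertion. Taking for $\ell$ the mean over $\{y=a_k\}$ shows that each $\phi_{jk}$ is of bounded type. $\square$

**Lemma 3.2.** *We have $\theta'\ge-C$ on $\mathbb R$. If $T\ge1$ and $0<T_1<T$, then*
$$
2\theta(T_1)\le N(T)+\frac{CT^2}{T-T_1}.\tag{3.1}
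$$

*Proof.* Since $|\Theta|=1$ on $\mathbb R$, (B1) gives
$$
\theta'(t)=\frac1\pi\sum_w\frac{\Im w}{|t-w|^2}+O(1),
$$
where $w$ runs over the zeros of $\Theta$ in $\mathbb C_+$. This proves the first assertion.

Now integrate over $[-T_1,T_1]$. Each $w$ contributes at most $1$. At most $N(T)$ of them satisfy $|w|\le T$, because $\Theta(z)\Theta(-z)=1$. For $|w|>T$,
$$
\int_{-T_1}^{T_1}\frac{dt}{|t-w|^2}\le\frac{2T_1}{|w|(|w|-T_1)}\le\frac{2T^2}{(T-T_1)|w|^2}.
$$
Since $\sum\Im w/|w|^2<\infty$, we obtain (3.1). $\square$

## 4. Proof of Theorem 2.1

### 4.1. Determinants of Fourier coefficients

By a *Fourier functional* we mean a map
$$
\ell(u)=\int_{\mathbb T_k}u(a_k,x)\,g(x)\,dx,
$$
where $1\le k\le\kappa$, and $g(x)$ is $\cos2\pi\langle m,x\rangle$ or $\sin2\pi\langle m,x\rangle$ for a nonzero vector $m$ of the lattice dual to $\Lambda_k$.

Separation of variables and the $L^2$ condition in (E2) give
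$$
\int_{\mathbb T_k}E_j(s)(y,x)\,g(x)\,dx=\rho(z)\,y^{d/2}K_{iz}(2\pi|m|y),\qquad y\ge a_k,\tag{4.1}
$$
and this identity continues meromorphically. The function $\rho$ is holomorphic wherever $E_j$ is, since for each $z$ the Bessel factor is nonzero for some $y$. In particular, $\rho$ is holomorphic on $\mathbb R$.

For Fourier functionals $\ell_1,\dots,\ell_\kappa$, put
$$
G(z)=\det\bigl(\ell_k(E_j(d/2-iz))\bigr)_{1\le j,k\le\kappa}.\tag{4.2}
$$

**Proposition 4.1.** *If $G\equiv0$ for every choice of $\ell_1,\dots,\ell_\kappa$, then $M$ is radial.*

We prove this in Section 5. For the rest of this section $M$ is not radial, and we fix a choice with $G\not\equiv0$.

By Lemma 3.1 and (E2), the function $G$ satisfies the hypotheses of (B1). By (E3) and the reality of the functionals,
$$
G(t)=\Theta(t)G(-t)=\Theta(t)\overline{G(t)},\qquad t\in\mathbb R.\tag{4.3}
$$

Let $n(T)$ be the number of zeros of $G$ in $(0,T]$, counted with multiplicity. By (4.1), $G$ is the product of $\kappa$ functions $K_{iz}(\xi_k)$, with $\xi_k>0$, and a function holomorphic on $\mathbb R$. For fixed $\xi>0$, the power series of the Bessel functions and Stirling's formula give
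$$
K_{it}(\xi)=\sqrt{\frac{2\pi}t}\,e^{-\pi t/2}\Bigl(\cos\Bigl(t\log\frac{2t}{e\xi}-\frac\pi4\Bigr)+O(t^{-1})\Bigr),\qquad t\to+\infty .
$$
Counting sign changes of each factor, we find
$$
n(T)\ge\frac\kappa\pi T\log T-CT\tag{4.4}
$$
for large $T$.

### 4.2. From real zeros to poles

Factor $G$ as in (B1). The function $e^H$ continues holomorphically across $\mathbb R$ and has the same real zeros as $G$. Hence the boundary function $\Im H(t)$ is continuous away from these zeros, and drops by $\pi\nu$ as $t$ increases through a zero of order $\nu$. Therefore $\Im H(t)+\pi n(t)$ extends continuously to $t>0$.

By (4.3), $\Theta=\epsilon^2e^{2iat}(B/B_0)^2e^{2i\Im H}$ on $\mathbb R$. Comparing continuous arguments, we get
$$
\pi\theta(t)=at+\arg B(t)-\arg B_0(t)+\Im H(t)+\pi n(t)+\text{const}.
$$
Here $\arg B$ is nondecreasing and $\arg B_0$ is bounded. Thus
$$
\theta(t)\ge n(t)-|\Im H(t)|-Ct\tag{4.5}
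$$
for all $t\ge1$ with $G(t)\ne0$.

Let $T$ be large and $T_1=T-T/\sqrt{\log T}$. The interval $[T_1,T]$ has measure at least $1/(2T\sqrt{\log T})$ with respect to $dt/(1+t^2)$. By (B2), it contains a point $t$ with $G(t)\neq0$ and $|\Im H(t)|\le CT\sqrt{\log T}$. Lemma 3.2, (4.5) and (4.4) now give
$$
\theta(T)\ge\theta(t)-CT\ge n(T_1)-CT\sqrt{\log T}\ge\frac\kappa\pi T\log T-CT\sqrt{\log T}.
$$
This is the first inequality in (2.2). Applying it at $T_1$ and using (3.1) gives the second. $\square$

## 5. Proof of Proposition 4.1

### 5.1. A criterion for extending a collar

Let $\mathbb T$ be a flat torus and $\delta>0$. Equip $X=[0,3\delta]\times\mathbb T$ with a smooth metric equal to $dr^2$ plus an $r$-dependent metric on $\mathbb T$. Write the volume element as $J(r,x)\,dr\,dx$, and assume that $J(0,x)=J_0$ is constant.

Put $P=\Delta+d^2/4$. For $\Im z>d$, let $U(z)$ be the solution of
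$$
(P+z^2)U=0,\qquad U|_{r=0}=1,\qquad U|_{r=3\delta}=0,
$$
and put $F_g(z)=\int_{\mathbb T}\partial_rU(0,x)\,g(x)\,dx$ for $g\in C^\infty(\mathbb T)$.

**Lemma 5.1.** *The functions $F_g$ are holomorphic and of bounded type in $\Im z>d$. If $\operatorname{mt}F_g\le-2\delta$ for all $g$ of mean zero, then $J(r,x)$ is independent of $x$ for $0\le r\le\delta$.*

*Proof.* For $\beta\in C_c^\infty((0,\infty)\times\mathbb T)$, let $u^\beta$ solve
$$
\partial_t^2u=Pu,\qquad u|_{r=0}=\beta,\qquad u|_{r=3\delta}=0,\qquad u|_{t\le0}=0 .
$$
This solution is smooth, and its derivatives are $O(e^{dt/2})$. For $t<3\delta$, the function $u^\beta(t)$ is supported in $X_t=\{r\le t\}$. We use approximate controllability: for each such $t>0$, the functions $u^\beta(t)$ are dense in $L^2(X_t)$. This is [KKL, Theorem 3.10], a consequence of Tataru's unique continuation theorem [Ta].

Let $\alpha=\alpha(t)$ be a boundary value independent of $x$. The Fourier transform of $u^\alpha$ in $t$ is $\hat\alpha U$. Hence $\hat\alpha F_g$ is the Fourier transform of $\int\partial_ru^\alpha(t,0,x)g(x)\,dx$, and the holomorphic function $F_g$ is of bounded type. Under the hypothesis on mean types, (B3) shows that
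$$
\partial_ru^\alpha(t,0,x)\ \text{ is independent of }x\text{ for }t\le2\delta.\tag{5.1}
$$

Next let $\beta$ have mean zero in $x$ for every $t$, and put
$$
q(t)=\int_{\mathbb T}\partial_ru^\beta(t,0,x)\,dx,\qquad I(t,t')=\int_Xu^\alpha(t)\,u^\beta(t').
$$
Green's formula and (5.1) give Blagoveshchenskii's identity in the form
$$
(\partial_t^2-\partial_{t'}^2)I=J_0\,\alpha(t)\,q(t'),\qquad t\le2\delta .
$$
The function $I$ vanishes near $t=0$ and near $t'=0$. Along the segment $t+t'=2\delta$, the left side is the derivative of $(\partial_t+\partial_{t'})I$. Integrating along this segment gives $\int_0^{2\delta}\alpha(t)q(2\delta-t)\,dt=0$ for all $\alpha$. Thus $q=0$ on $[0,2\delta]$.

This has two consequences. First, $I$ solves the homogeneous wave equation on $[0,2\delta]^2$ with zero Cauchy data at $t=0$, so $I(t,t)=0$ for $t\le\delta$. Second, $Q(t)=\int_Xu^\beta(t)$ satisfies $Q''=(d^2/4)Q-J_0q$, so $Q=0$ on $[0,2\delta]$.

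For $0<t\le\delta$, let $\mathcal V_t$ be the closure of the set of all $u^\alpha(t)$. Let $\mathcal W_t$ be the closure of the set of all $u^\beta(t)$ with $\beta$ of mean zero in $x$. By controllability and the first consequence,
$$
L^2(X_t)=\mathcal V_t\oplus\mathcal W_t
$$
is an orthogonal decomposition. By the second, $\mathbf 1_{X_t}\in\mathcal V_t$. Delaying $\alpha$ shows that $\mathcal V_t\subset\mathcal V_\delta$. Therefore $\mathcal V_\delta$ contains every square integrable function of $r$ on $X_\delta$.

Finally, take $\beta=e^{ikt}\alpha(t)g(x)$ with $g$ of mean zero. The leading term of geometric optics gives
$$
u^\beta(\delta)=e^{ik(\delta-r)}\alpha(\delta-r)\,g(x)\bigl(J_0/J(r,x)\bigr)^{1/2}+O(k^{-1})
$$
in $L^2(X)$ as $k\to\infty$. This function is orthogonal to $e^{-ikr}\chi(r)$ for every $\chi\in C_c^\infty(0,\delta)$. Letting $k\to\infty$ and varying $\alpha$ and $\chi$, we obtain
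$$
\int_{\mathbb T}g(x)J(r,x)^{1/2}dx=0,\qquad 0<r<\delta .
$$
Since $g$ is an arbitrary function of mean zero, the lemma follows. $\square$

### 5.2. Fronts of disjoint collars

Let $C_j=C_j(L_j)$, $1\le j\le\kappa$, be pairwise disjoint collars, and put $Y=M\setminus\bigcup C_j$. The set $Y$ is compact, and its boundary is the union of the fronts $\Sigma_j$.

Suppose that $J_j(L_j)>0$ for all $j$, so that each $\Psi_j$ is a local diffeomorphism along $r=L_j$. We say that $\Sigma_j$ has a *contact* at $x$ if $\Psi_j(L_j,x)=\Psi_k(L_k,x')$ for some $(k,x')\ne(j,x)$. Near such a point we have two disjoint domains with smooth boundaries passing through it. Their outer normals must be opposite. Hence
$$
\Psi_j(L_j+\varepsilon,x)=\Psi_k(L_k-\varepsilon,x')\qquad\text{for all }\varepsilon\in\mathbb R.\tag{5.2}
$$

**Lemma 5.2.** *The manifold $M$ is radial in each of the following cases.*

1. *$J_j(L_j)=0$ for some $j$.*
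2. *All $J_k(L_k)$ are positive, and $\Psi_j((L_j,L_j+\varepsilon_0)\times\mathbb T_j)$ is disjoint from $Y$ for some $j$ and some $\varepsilon_0>0$.*

*Proof.* (1) Approximate $\mathbf 1_{C_j}$ by smooth monotone functions of $r$ that pass from $1$ to $0$ inside $(L_j-\varepsilon,L_j)$. The $L^1$ norms of their gradients tend to $J_j(L_j)=0$. So $\mathbf 1_{C_j}$ has zero distributional gradient. Since $M$ is connected, $C_j$ has full measure, and (R1) holds.

(2) By connectedness, the given set lies in a single collar $C_k$. Fix $x\in\mathbb T_j$. The point $\Psi_j(L_j,x)$ does not lie in $C_k$, but it is the limit of the points $\Psi_j(L_j+\varepsilon,x)\in C_k$ as $\varepsilon\downarrow0$. Their coordinates in $C_k$ therefore accumulate at some $(L_k,x')$. Local injectivity of $\Psi_j$ shows that $(k,x')\ne(j,x)$. Thus (5.2) holds for every $x$, with some $x'=\sigma(x)\in\mathbb T_k$.

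Taking a small $\varepsilon>0$ in (5.2) shows that $\sigma$ is a local diffeomorphism. Taking $\varepsilon<0$ shows that it is injective. As the tori are compact and connected, $\sigma$ is a diffeomorphism. Hence $\Sigma_j=\Sigma_k$, and $C_j\cup\Sigma_j\cup C_k$ is open and closed, so it equals $M$.

If $k=j$, we have (R1). Suppose that $k\ne j$. Then $\kappa=2$. By (5.2) the front has no contact with itself, because every normal geodesic continues into $C_k$. Therefore $\Psi_j$ is a diffeomorphism onto $M$. Its Jacobian at $(L_j+\varepsilon,x)$ is $J_k(L_k-\varepsilon)|\det d\sigma(x)|$ for $\varepsilon\ge0$. The case $\varepsilon=0$ shows that $|\det d\sigma|$ is constant. Together with (5.2), this gives (R2). $\square$

### 5.3. Completion of the proof

Assume that all the determinants (4.2) vanish and that $M$ is not radial. We derive a contradiction.

The matrix $(\ell(E_j))$, with one row for each Fourier functional, has rank less than $\kappa$ over the field of meromorphic functions. By Cramer's rule there are functions $p_1,\dots,p_\kappa$, not all zero, such that
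$$
u(z)=\sum_jp_j(z)E_j(d/2-iz)
$$
is annihilated by every Fourier functional. Each $p_j$ can be taken to be zero or, up to sign, a minor of the matrix, where the empty minor is $1$. By (4.1), $u$ depends only on $y$ in every cusp. For $z=iv$ with $v>d$, the function $u$ is real and
$$
\Delta u=\tau^2u,\qquad \tau^2=v^2-d^2/4>0 .
$$

Choose pairwise disjoint collars $C_j(L_j)$ with $\sum L_j$ as large as possible. This can be done: the set of admissible tuples contains $(r_1,\dots,r_\kappa)$ and is closed, and it is bounded because $M_0$ has finite diameter. By Lemma 5.2(1), all $J_j(L_j)$ are positive.

By (2.1) and unique continuation for second order elliptic equations, $u$ equals a function $f_j(r)$ on the whole of $C_j$. This function is smooth up to $r=L_j$. Put
$$
c_j(z)=f_j(L_j)=u(z)\bigl(\Psi_j(L_j,x)\bigr).
$$
By Lemma 3.1, $c_j$ is holomorphic and of bounded type in $\Im z>d$. For $z=iv$, the maximum principle gives
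$$
|u|\le\max_k|c_k|\quad\text{on }Y.\tag{5.3}
$$

**Step 1: a front carrying the largest value has no contact.** Fix $v>d$ with $u(iv)\not\equiv0$, and let $j$ be an index for which $|c_j(iv)|$ is largest. Changing the sign of $u$ if necessary, assume $c_j\ge0$. We claim that
$$
c_j>0\quad\text{and}\quad f_j'(L_j)<0.\tag{5.4}
$$
By unique continuation, $f_j\not\equiv0$. So if (5.4) fails, the differential equation for $f_j$ leaves three possibilities:

- $c_j=0$ and $f_j'(L_j)\ne0$;
- $c_j>0$ and $f_j'(L_j)>0$;
- $c_j>0$, $f_j'(L_j)=0$ and $f_j''(L_j)=\tau^2c_j>0$.

In each case Taylor's formula gives $|u(\Psi_j(L_j+\varepsilon,x))|>c_j$ for all small $\varepsilon>0$, uniformly in $x$. By (5.3), these points lie outside $Y$. Then Lemma 5.2(2) makes $M$ radial, contrary to our assumption. This proves (5.4).

If $\Sigma_j$ had a contact with $\Sigma_k$, where possibly $k=j$, then (5.2) would give $c_k=c_j$ and $f_k'(L_k)=-f_j'(L_j)>0$. This contradicts (5.4) for the index $k$. Hence $\Sigma_j$ has no contact.

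**Step 2: choice of a front.** The $E_j$ are linearly independent, so $u(iv)\not\equiv0$ for some $v>d$. By (5.4), the $c_k$ do not all vanish identically. Take a sequence $v_n\to\infty$ along which $v^{-1}\log\max_k|c_k(iv)|$ tends to its upper limit and the maximum is attained by one fixed index $j$. Then
$$
\operatorname{mt}c_j=\max_k\operatorname{mt}c_k,\tag{5.5}
$$
and $\Sigma_j$ has no contact by Step 1. Consequently, for some $\delta>0$, the map $\Psi_j$ embeds $(-\infty,L_j+3\delta]\times\mathbb T_j$ with image disjoint from the other collars. In particular,
$$
X=\Psi_j([L_j,L_j+3\delta]\times\mathbb T_j)\subset Y .
$$

**Step 3: this collar can be extended.** Shift $r$ by $L_j$ and use the notation of Section 5.1 on $X$. For any $v>d$, the function $W=u(iv)-c_j(iv)U(iv)$ satisfies $\Delta W=\tau^2W$. It vanishes at $r=0$, and $|W|\le\max_k|c_k|$ at $r=3\delta$ by (5.3).

Let $A=\sup_X|\partial_rJ/J|$ and $\gamma=(\tau^2+A^2/4)^{1/2}$, and put
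$$
b(r)=e^{A(3\delta-r)/2}\,\frac{\sinh\gamma r}{\sinh3\gamma\delta}.
$$
Then $b(0)=0$, $b(3\delta)=1$, $b'>0$ and $b''+Ab'=\tau^2b$. Hence $\Delta b\le\tau^2b$, and the maximum principle gives $|W|\le b\max_k|c_k|$ on $X$. Therefore
$$
|\partial_rW(0,x)|\le b'(0)\max_k|c_k(iv)|\le Cv\,e^{-3\delta v}\max_k|c_k(iv)| .
$$
Since $\partial_ru(0,x)$ is independent of $x$, we have $c_jF_g=-\int\partial_rW(0,x)g(x)\,dx$ for every $g$ of mean zero. By (B3) and (5.5),
$$
\operatorname{mt}c_j+\operatorname{mt}F_g\le\operatorname{mt}c_j-3\delta .
$$
Thus $\operatorname{mt}F_g\le-3\delta$, and Lemma 5.1 shows that $C_j(L_j+\delta)$ is a collar. It is disjoint from the other collars, which contradicts the maximality of $\sum L_j$. $\square$

## 6. Proof of Theorems 2.2 and 2.3

Let $M$ be radial and write $J=J_1$. By (2.1), the substitution $\psi=J^{1/2}f$ turns the equation $(\Delta+s(d-s))f(r)=0$ into
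$$
-\psi''+V\psi=z^2\psi,\qquad V=\frac{(J^{1/2})''}{J^{1/2}}-\frac{d^2}4 .\tag{6.1}
$$
The potential $V$ vanishes in the cusps. In $Z_1$, the functions $y^s$ and $y^{d-s}$ correspond to $e^{izr}$ and $e^{-izr}$.

### 6.1. The case (R2)

Here $V\in C_c^\infty(\mathbb R)$. It is not identically zero, because $J^{1/2}$ is a square integrable eigenfunction. By uniqueness in (E2), the Eisenstein functions are the scattering solutions of (6.1).

Up to a constant and an exponential factor, $\Theta(z)$ is therefore $w(-z)/w(z)$, where $w$ is the Wronskian of the two Jost solutions. With finitely many exceptions, its poles are the resonances of $V$. By Zworski's theorem [Zw], their number in $|z|\le T$ is asymptotic to $2T/\pi$ times the length of the convex hull of $\operatorname{supp}V$. This length is positive.

### 6.2. The case (R1)

Let $C(L)$ be a dense collar. Its complement is its front, which has measure zero. The function $r$ extends to a Lipschitz function on $M$, equal to $L$ on the front.

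*Reduction to one variable.* Let $s>d$ be real, let $f(r)$ be the mean of $E=E_1$ over the level $r$, and put $e=E-f(r)$. Then $e$ is Lipschitz, decays rapidly in the cusp together with its gradient, and has mean zero on every level. With $\tau^2=s(s-d)$, we have
$$
\int_M(\nabla E\cdot\nabla e+\tau^2Ee)=0,\qquad\int_M(\nabla f\cdot\nabla e+\tau^2fe)=0 .
$$
The first identity follows from the equation for $E$, and the second from integration over the levels. Subtracting gives $e=0$. By analytic continuation, $E=f(r)$ for all $s$.

Put $c(z)=f(L)$. The divergence theorem on the complement of $C(r)$ gives
$$
J(r)f'(r)=s(d-s)\int_r^LJ(r')f(r')\,dr',\qquad f(L)=c.\tag{6.2}
$$
The Riccati equation gives $(J'/J)'\le-\operatorname{Ric}(\partial_r,\partial_r)$. Hence $J'/J$ is bounded above on $[r_1,L)$, and $J(r')\le CJ(r)$ for $r_1\le r\le r'<L$. So (6.2) is a Volterra equation with bounded kernel, and $c=0$ forces $f=0$. The same holds for the leading Laurent coefficient of $f$ at a pole.

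*An entire function.* By (E3), $E\not\equiv0$ at every regular point $z\ne0$. Hence $c$ has no zeros except possibly at $z=0$, and $D(z)=z^k/c(z)$ is entire for some $k\ge0$. It has finitely many zeros in $\Im z\ge0$. The functional equation gives
$$
\Theta(z)=\frac{c(z)}{c(-z)}=(-1)^k\frac{D(-z)}{D(z)} .
$$
By Lemma 3.1, both $D(z)$ and $D(-z)$ are of bounded type in $\mathbb C_+$. Therefore (B4) yields
$$
\lim_{T\to\infty}\frac{N(T)}T=\frac{\operatorname{mt}\Theta-2\operatorname{mt}c}\pi .\tag{6.3}
$$
It remains to show that this limit is positive.

*The potential is not zero.* Let $z=iv$ with $v>d$. Iterating (6.2) gives $f/c\ge1$. Since $f>0$ high in the cusp, we have $f\ge c>0$, and then $f'<0$ on $(-\infty,L)$.

Suppose that $V=0$ on $(-\infty,L)$. Then $J=e^{dr}$, so $J(L)>0$. As the collar is dense, its front must have a contact. By (5.2), the function $\varepsilon\mapsto f(L-|\varepsilon|)$ is smooth, so $f'(L)=f'''(L)=0$. But the equation $f''+df'=\tau^2f$ then gives $f'''(L)=-d\tau^2c\ne0$, a contradiction. Hence $r_*=\inf\operatorname{supp}V<L$. Fix $r^*\in(r_*,L)$.

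*The mean type of $c$.* For $r\le r_*$ we have $\psi=e^{-vr}+\Theta(iv)e^{vr}$. Let $\psi_0$ be the solution of (6.1) equal to $e^{vr}$ there. Then $\psi_0'\psi-\psi_0\psi'=2v$.

As $v\to\infty$, we have $\psi_0(r^*)\sim e^{vr^*}$ and $\psi_0'(r^*)\sim ve^{vr^*}$. Also $\psi'(r^*)\le C\psi(r^*)$, because $f'<0$. It follows that $\psi(r^*)=O(e^{-vr^*})$. Since $0<c\le f(r^*)$, we obtain
$$
\operatorname{mt}c\le-r^* .\tag{6.4}
$$

*The mean type of $\Theta$.* Put $m(v)=\psi'(r_*)/\psi(r_*)$. Then
$$
m(v)=-v\,\frac{1-\Theta(iv)e^{2vr_*}}{1+\Theta(iv)e^{2vr_*}} .
$$
Because $0<\psi(r^*)\le C\psi(r_*)$, the function $m(v)$ differs by $O(ve^{-(r^*-r_*)v})$ from the Weyl function of (6.1) on $[r_*,r^*]$ with the Dirichlet condition at $r^*$.

Suppose that $\operatorname{mt}\Theta<-2r_*$. Then this Weyl function equals $-v+O(e^{-2\varepsilon v})$ for some $\varepsilon>0$. Simon's local Borg–Marchenko theorem [Si] states that if two Weyl functions differ by $O(e^{-2\varepsilon v})$ at the energy $-v^2\to-\infty$, then the potentials agree on the initial interval of length $\varepsilon$. Thus $V$ vanishes just to the right of $r_*$, which contradicts the definition of $r_*$. Hence $\operatorname{mt}\Theta\ge-2r_*$.

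Together with (6.4), this shows that the limit in (6.3) is at least $2(r^*-r_*)/\pi>0$. The first assertion of Theorem 2.2 is proved. The others follow from it and Theorem 2.1. $\square$

### 6.3. Eigenvalues

For every surface with cusps, Parnovski's Weyl law ([Pa]; see also [Bo2, Theorem 2]) states that
$$
N_{\rm pp}(T)+\theta(T)=\frac{\operatorname{vol}M}{4\pi}T^2-\frac\kappa\pi T\log T+O(T).
$$
If $M$ is not radial, insert the first inequality of (2.2). If $M$ is radial, Theorem 2.2 and Lemma 3.2 with $T_1=T/2$ give $\theta(T)=O(T)$. This proves Theorem 2.3. $\square$

## 7. Miscellaneous Remarks

(1) For $d=1$, the metric on a collar is $dr^2+J(r)^2dx^2$. In case (R2), $M$ is therefore a cylinder of revolution. In case (R1) with $J(L)=0$, the front is a point, and $M$ is a plane of revolution. If $J(L)>0$, density forces a contact at every point of the front. The map $\sigma$ of Lemma 5.2 is then an isometric involution of the circle without fixed points, so it is the half turn, and $M$ is a Möbius band of revolution. Conversely, these three kinds of surfaces are radial.

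(2) A hyperbolic manifold is never radial, because it would have $J=e^{dr}$ and $V=0$, which was excluded in Section 6. For $d\ge2$, Theorem 2.1 thus improves the constant that follows from [Ke] even in constant curvature. We do not know whether $2\kappa/\pi$ is attained in every dimension.

(3) Since $\sum\Im w/|w|^2<\infty$, only $o(T)$ of the poles counted by $N(T)$ satisfy $d/2-\Re s\ge\varepsilon|s-d/2|$. Hence the bound (2.2) also holds for the poles in an arbitrarily thin sector along the critical line.

(4) We do not know whether the error term $T\sqrt{\log T}$ in (2.2) can be replaced by $T$. Also, the argument does not distinguish arithmetic from non-arithmetic surfaces. It therefore does not reach the prediction of Phillips and Sarnak [PS] that the poles dominate Weyl's law for a generic hyperbolic surface.

## References

[Be] M. I. Belishev, *Boundary control in reconstruction of manifolds and metrics (the BC method)*, Inverse Problems 13 (1997), R1–R45.

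[Bo1] Y. Bonthonneau, *Resonance-free regions for negatively curved manifolds with cusps*, arXiv:1505.02600.

[Bo2] Y. Bonthonneau, *Weyl laws for manifolds with hyperbolic cusps*, arXiv:1512.05794.

[CdV] Y. Colin de Verdière, *Pseudo-laplaciens II*, Ann. Inst. Fourier 33 (1983), 87–113.

[dB] L. de Branges, *Hilbert Spaces of Entire Functions*, Prentice-Hall, 1968.

[Hu] M. N. Huxley, *Scattering matrices for congruence subgroups*, in: Modular Forms (Durham, 1983), Horwood, 1984, 141–156.

[KKL] A. Katchalov, Y. Kurylev and M. Lassas, *Inverse Boundary Spectral Problems*, Chapman & Hall/CRC, 2001.

[Ke] D. Kelmer, *On distribution of poles of Eisenstein series and the length spectrum of hyperbolic manifolds*, arXiv:1402.4780.

[Ko] P. Koosis, *The Logarithmic Integral I*, Cambridge University Press, 1988.

[Le] B. Ya. Levin, *Lectures on Entire Functions*, American Mathematical Society, 1996.

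[MP] N. Makarov and A. Poltoratski, *Meromorphic inner functions, Toeplitz kernels and the uncertainty principle*, in: Perspectives in Analysis, Springer, 2005, 185–252.

[Mü1] W. Müller, *Spectral theory for Riemannian manifolds with cusps and a related trace formula*, Math. Nachr. 111 (1983), 197–288.

[Mü2] W. Müller, *Spectral geometry and scattering theory for certain complete surfaces of finite volume*, Invent. Math. 109 (1992), 265–305.

[Pa] L. B. Parnovski, *Spectral asymptotics of the Laplace operator on surfaces with cusps*, Math. Ann. 303 (1995), 281–296.

[PS] R. S. Phillips and P. Sarnak, *On cusp forms for co-finite subgroups of $PSL(2,\mathbb R)$*, Invent. Math. 80 (1985), 339–364.

[Sa] A. Savo, *Geometric rigidity of constant heat flow*, arXiv:1709.03447.

[Se] A. Selberg, *Remarks on the distribution of poles of Eisenstein series*, in: Festschrift in Honor of I. I. Piatetski-Shapiro, Part II, Weizmann, 1990, 251–278.

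[Si] B. Simon, *A new approach to inverse spectral theory, I. Fundamental formalism*, Ann. of Math. 150 (1999), 1029–1057.

[Su] M. Suzuki, *Hamiltonians arising from $L$-functions in the Selberg class*, J. Funct. Anal. 281 (2021).

[Ta] D. Tataru, *Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem*, Comm. Partial Differential Equations 20 (1995), 855–884.

[Zw] M. Zworski, *Distribution of poles for scattering on the real line*, J. Funct. Anal. 73 (1987), 277–296.
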